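\documentclass[10pt, oneside]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[all]{xy}
\usepackage[textwidth=14.5cm, textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
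\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fl}{\mathsf{F}}
\newcommand{\tFl}{\widetilde{\mathsf{F}}}
\newcommand{\Vx}{\mathsf{V}}
\newcommand{\Comm}{\mathsf{Comm}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\sm}{\wedge}
\newcommand{\lra}{\longrightarrow}
\newcommand{\adm}{\preccurlyeq}
\newcommand{\algin}[2]{#1\textnormal{--alg-in--}#2}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\tel}{tel}

\title[Rational commutative equivariant ring spectra]{An algebraic model for rational commutative equivariant ring spectra over compact Lie groups}
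\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $N_\infty$--operad specifies which multiplicative norms a commutative ring $G$--spectrum carries. For every compact Lie group $G$ and every such operad $\cO$ we construct an explicit symmetric monoidal category of differential graded modules, and we show that its commutative algebras model the $\cO$--algebras in rational $G$--spectra. The same holds for strictly commutative ring $G$--spectra. The model is written in terms of flags of subgroups, the cohomology of their Weyl groups, and Euler classes. As an example we obtain rational circle-equivariant elliptic cohomology as a strictly commutative ring spectrum.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group and consider rational $G$--spectra indexed on a complete universe. Greenlees conjectured that their homotopy theory has an algebraic model. Such models have been constructed for finite groups, for tori \cite{GS} and for several groups of small rank; see \cite{BK} for a survey. Many of the $G$--spectra that one wants to study are commutative rings, and the strongest form of the conjecture listed in \cite{Cop} asks for a model of these as well.

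Commutativity has many levels in this setting. They are governed by the $N_\infty$--operads of Blumberg and Hill \cite{BH} and differ in which multiplicative norms are present. Barnes, Greenlees and K\c{e}dziorek showed that commutative algebras in the usual algebraic model see only the lowest level, which has no norms, when $G$ is finite \cite{BGK1} or the circle \cite{BGK2}. This leaves a question: is there an algebraic model at every level of commutativity and for every compact Lie group?

\subsubsection*{Contribution of this paper}
We show that there is. For each $G$, and for $\cO$ either an $N_\infty$--operad or the commutative operad $\Comm$, we define a symmetric monoidal category $\cA_\cO(G)$ whose commutative algebras model rational $\cO$--algebras. The norms are built into $\cA_\cO(G)$ as linear maps, so the algebras on the algebraic side are commutative in the ordinary sense. The proof does not assume an algebraic model for the underlying $G$--spectra.

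Three observations make this possible. A norm joins subgroups of the same dimension, so the filtration of $G$--spectra by the dimension of the isotropy groups lifts to $\cO$--algebras. The restriction of a norm to a subgroup which meets every component has a single double coset, so norms and these restrictions fit into one diagram, indexed on flags of subgroups. Finally, the functors that glue the layers of the filtration together are obtained from this diagram by inverting Euler classes. A localisation is determined by a universal property, so the only formality statement needed concerns one diagram of polynomial rings.

\subsubsection*{Relation to other work}
For finite $G$, Wimmer \cite{Wim} described strictly commutative rational ring $G$--spectra as diagrams on the orbit category. Tigilauri \cite{Tig} and Balderrama, Davies and Linskens \cite{BDL} extended this to partial systems of norms, and the latter also treat global rings for finite groups. Wimmer also describes, by diagrams of ring spectra, the commutative rings that are complete for a family of finite subgroups of a compact Lie group. This is the bottom layer of our filtration, and our treatment of a single layer follows his method. We know of no earlier algebraic model for rings with non-trivial norms and unrestricted isotropy over any group of positive dimension.

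Flags of subgroups, and Euler classes inverted in a product of cohomology rings, come from the work of Greenlees and Shipley \cite{Gre99, GS}. Balchin, Barthel and Greenlees \cite{BBG} decompose rational $G$--spectra for general $G$ into pieces which are individually algebraic. Our model uses complete modules, as do the model of Pol and Williamson for cofree spectra \cite{PW} and the complete model of Balchin and Greenlees for the circle \cite{BG}.

Our result differs in form from Greenlees' conjecture in two ways. The category $\cA_\cO(G)$ is additive but in general not abelian, so we say nothing about injective dimension. Also, the comparison is an equivalence of $\infty$--categories, and we do not present it by Quillen functors.

\subsubsection*{An algebraic model}
For a subgroup $H$ let $R(H)$ be the rational cohomology of the classifying space of the identity component of the Weyl group $W_GH$. It is a polynomial ring. There is a similar ring $R(K,H)$ for a pair $K\leqslant H$ with $H/K$ connected. A commutative algebra $M$ in $\cA_\cO(G)$ consists of the following data, equivariant for conjugation.
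\begin{itemize}
\item For each $H$, a commutative differential graded $R(H)$--algebra $M(H)$, which is flat and is complete at the augmentation ideal $\fm$.
\item For each inclusion $K\leqslant H$ of finite index along which $\cO$ has a norm, an algebra map $M(K)\to M(H)$.
\item For each $H$ and each $a<\dim H$, an algebra map
\[
M(H)\lra \Big(\cE_H^{-1}\big(\textstyle\prod_{K} R(K,H)\otimes_{R(K)}M(K)\big)^H\Big)^{\wedge}_{\fm}.
\]
Here $K$ runs over the subgroups of dimension $a$ with $H/K$ connected, and $\cE_H$ is a set of Euler classes.
\end{itemize}
The maps of the first kind are transitive, those of the second kind are coassociative, and the two kinds commute. Our main result is Theorem \ref{thm:main}, which gives an equivalence of homotopy theories
\[
\algin{\cO}{(G\textnormal{--}\Sp)_\bQ}\ \simeq\ \algin{\Comm}{\cA_\cO(G)}.
\]
The weak equivalences on the right are the quasi-isomorphisms. If $X$ corresponds to $M$, then $M(H)/\fm M(H)$ models the geometric fixed points $\Phi^HX$.

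\subsubsection*{Outline of the paper}
Section \ref{sec:operads} recalls $N_\infty$--operads and lifts the dimension filtration to their algebras. Sections \ref{sec:flags} and \ref{sec:model} define the model. Section \ref{sec:diagrams} sets up the category of diagrams in which topology and algebra are compared. In Section \ref{sec:strategy} we axiomatise the process of gluing by Euler classes and show that it has a unique outcome. Section \ref{sec:top} verifies the axioms for $\cO$--algebras. Section \ref{sec:alg} verifies them for the model and deduces the main theorem. Section \ref{sec:examples} contains examples, and the appendix proves the formality statement.

\subsubsection*{Notation}
Subgroups are closed, $H_e$ is the identity component of $H$, $W_HK=N_H(K)/K$ and $n=\dim G$. Cohomology is rational. Except in the appendix we grade homologically, so cohomology lies in degrees $\leqslant 0$. Products and completions are formed in graded objects. We write $\CAlg$ for the $\infty$--category of rational $E_\infty$--rings, which is presented by commutative differential graded $\bQ$--algebras (cdgas). A functor is left exact if it preserves finite limits.

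\section{Recollections on \texorpdfstring{$N_\infty$}{N-infinity}--operads and their algebras}\label{sec:operads}

Throughout, $\cO$ is either $\Comm$ or an $N_\infty$--operad \cite{BH}. In the second case $\cO(m)$ is a $\Sigma_m$--free universal space for a family of subgroups of $G\times\Sigma_m$ that contains all $H\times\{1\}$.

We index operations by finite sets. If $S$ is a finite $H$--set, then $\cO(S)^H$ is empty or contractible, and in the second case $S$ is \textbf{admissible}. Write $K\adm H$ if $K$ is open in $H$ and $H/K$ is admissible. Operad composition shows, as in \cite[Section 4]{BH}, that $\adm$ is a conjugation invariant partial order, that
\[
K\adm H \text{ and } J\leqslant H \quad\Longrightarrow\quad K\cap J\adm J,
\]
and that $S$ is admissible exactly when all its orbits are. For $\Comm$, the relation $K\adm H$ says just that $K$ is open in $H$.

We use orthogonal $G$--spectra \cite{MM}, evaluated on representations of all subgroups as in \cite[Chapter 3]{Sch}. Choose representations $0=U_0\subset U_1\subset\cdots$ exhausting a complete $G$--universe and put
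\[
(QX)(V)=\tel_m\ \Omega^{V\otimes U_m}X(V\oplus V\otimes U_m).
\]
This is the fibrant replacement of Kro \cite{Kro}; see \cite[Theorem 5.13]{WY} for compact Lie groups. It is continuous and lax symmetric monoidal, where the product takes the maximum of the telescope coordinates. So it preserves $\cO$--algebras. The map $X\to QX$ is a stable equivalence. If $V$ is any $H$--representation with $V^H\neq0$, then the $V\otimes U_m$ exhaust a complete $H$--universe, and hence
\begin{equation}\label{eq:Q}
\pi_k\big((QX)(V)^H\big)\cong\pi_k^H(S^V\sm X)\qquad (k\geqslant0).
\end{equation}

The positive stable model structure lifts to $\cO$--algebras, by the path object argument applied to $Q$; see \cite[Corollary 5.15]{WY}. Let $\Alg$ and $\Sp^G$ be the $\infty$--categories of $\cO$--algebras and of $G$--spectra, and let $\bP$ be the derived free algebra functor.

\begin{lemma}\label{lem:monadic}
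The forgetful functor $\Alg\to\Sp^G$ is conservative and preserves limits and geometric realisations. In particular it is monadic.
\end{lemma}
\begin{proof}
Only realisations need comment. They commute with smash products, so the realisation of a simplicial $\cO$--algebra is formed in $G$--spectra. Cofibrations of algebras are $h$--cofibrations of spectra, by the usual filtration of a pushout along a free map \cite[Proposition 5.10]{HH}. The degeneracies of a Reedy cofibrant simplicial algebra are therefore $h$--cofibrations, and its realisation is a homotopy colimit in both categories.
\end{proof}

Write $\Phi^H_kX=\colim_W\pi_{k+W^H}(X(W)^H)\otimes\bQ$ for the rational geometric homotopy groups, where $W$ runs over $H$--representations. If $X$ is an $\cO$--algebra, then $\Phi^H_*X$ is a graded commutative ring. For $K\adm H$, a point $\omega\in\cO(H/K)^H$ gives based maps
\[
X(W)^K\lra X(\mathrm{Ind}_K^HW)^H,\qquad \xi\longmapsto\omega\big((h\xi)_{hK\in H/K}\big).
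\]
Since $(\mathrm{Ind}_K^HW)^H\cong W^K$, these induce an additive map $N_K^H\colon\Phi^K_*X\to\Phi^H_*X$, the \textbf{geometric norm}. It is independent of $\omega$ and compatible with conjugation. The next calculation follows the one for finite subgroups in \cite{Wim}.

\begin{proposition}\label{prop:free}
For every $G$--spectrum $X$, norms and products induce an isomorphism
\[
\theta\colon\Sym\Big(\big(\textstyle\bigoplus_{K\adm H}\Phi^K_*X\big)_H\Big)\lra\Phi^H_*(\bP X).
\]
\end{proposition}
\begin{proof}
Both sides commute with sequential homotopy colimits. So we may assume that $X=F_UA$ is the free spectrum on a based $G$--CW complex $A$ at a level $U$ with $U^G\neq0$. Let $\Th(V,W)$ be the Thom space of the complement bundle over the space of linear isometries $V\to W$. At level $W$, the $m$th summand of $\bP X$ is the $\Sigma_m$--orbit space of
\[
\cO(m)_+\sm\Th(U\otimes\bR^m,W)\sm A^{\sm m}.
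\]
The action is free away from the base point, even for $\Comm$, because $U\neq0$. The $H$--fixed points of the orbit space are therefore
\[
\bigvee_{[S]}\big(\cO(S)_+\sm\Th(U\otimes\bR[S],W)\sm A^{\sm S}\big)^H/\Aut_H(S),
\]
where $[S]$ runs over the isomorphism classes of $H$--sets with $m$ elements. Only admissible $S$ contribute. If $S=\coprod_iH/K_i$, then $(U\otimes\bR[S])^H\cong\bigoplus_iU^{K_i}$ and $(A^{\sm S})^H\cong\bigwedge_iA^{K_i}$. The space of $H$--isometries $U\otimes\bR[S]\to W$ becomes highly connected as $W$ grows. Hence $S$ contributes the $\Aut_H(S)$--coinvariants of $\bigotimes_i\Phi^{K_i}_*X$.

The group $\Aut_H(S)$ is a product of wreath products of Weyl groups $W_HK$ with symmetric groups, so the sum over all $S$ is the source of $\theta$. The identifications just made are the diagonal maps that define norms, so the resulting isomorphism is $\theta$.
\end{proof}

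Let $\cF_d$ be the family of subgroups of dimension at most $d$, and put
\[
L_{\leqslant d}X=F(E\cF_{d+},X_\bQ),\qquad L_dX=F(E\cF_{d+},\widetilde E\cF_{d-1}\sm X_\bQ).
\]
These are the localisations at the maps which induce isomorphisms on $\Phi^H_*$ for $\dim H\leqslant d$ and for $\dim H=d$ respectively. Let $\Sp^G_d$ be the category of $L_d$--local spectra. Let $\Alg_{\leqslant d}$ and $\Alg_d$ be the full subcategories of algebras whose underlying spectra are $L_{\leqslant d}$--local and $L_d$--local.

\begin{corollary}\label{cor:lift}
The functors $L_{\leqslant d}$ and $L_d$ lift to left exact localisations of $\Alg$, with images $\Alg_{\leqslant d}$ and $\Alg_d$.
\end{corollary}
\begin{proof}
If $K\adm H$ then $\dim K=\dim H$. So by Proposition \ref{prop:free} the monad $\bP$ preserves both classes of local equivalences. The endofunctors with this property form a monoidal $\infty$--category whose action on $\Sp^G$ is compatible with the localisation. By \cite[Proposition 2.2.1.9]{HA} the localisation passes to modules over $\bP$, and these form $\Alg$ by Lemma \ref{lem:monadic}. Left exactness is checked on underlying spectra.
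\end{proof}

The functor $L_{\leqslant n}$ is rationalisation. Thus $\Alg_{\leqslant n}$ is the $\infty$--category obtained from $\cO$--algebras by inverting the rational equivalences, which is the one we want to describe.

\section{Combinatorics of flags}\label{sec:flags}

A subgroup $K\leqslant H$ is \textbf{full} if $KH_e=H$, that is, if $H/K$ is connected. Fullness is transitive, and a proper full subgroup has smaller dimension. We will repeatedly use the following fact.
\begin{equation}\label{eq:onecoset}
\parbox{11.5cm}{If $K$ is open in $H$ and $J$ is full in $H$, then $J\cap K$ is full in $K$ and $J/(J\cap K)\to H/K$ is a bijection.}
\end{equation}
Indeed $H=JK=KJ$, which also gives $K/(J\cap K)\cong H/J$.

\begin{definition}
A \textbf{flag} is a chain $x=(x_0<\cdots<x_k)$ of subgroups of $G$, with $k\geqslant 0$, in which each term is a proper full subgroup of the next. Put
\[
N(x)=\textstyle\bigcap_iN_G(x_i),\qquad L(x)=N(x)_e/(x_0)_e,\qquad R(x)=H^*(BL(x)).
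\]
For $y=(y_0<\cdots<y_l)$, write $y\leqslant x$ if there is an increasing injection $\alpha\colon[l]\to[k]$ such that $y_l\adm x_{\alpha(l)}$ and $y_j=y_l\cap x_{\alpha(j)}$ for all $j$.
\end{definition}

The group $L(x)$ is compact and connected, so $R(x)$ is a polynomial ring on generators of even degree. We write $\fm$ for its augmentation ideal. We identify a subgroup $H$ with a flag of length zero; then $L(H)$ is a finite cover of $(W_GH)_e$. If $K$ is full in $y_0$, then $(K,y)$ denotes the flag obtained by putting $K$ in front of $y$, with the convention that $(y_0,y)=y$. For $K$ full in $H$ we put
\[
Z(K,H)=N_{H_e}(K)/K_e.
\]
Since $H=KH_e$, the map $Z(K,H)\to W_HK$ is surjective with finite kernel.

\begin{lemma}\label{lem:flags}
The relation $\leqslant$ is a $G$--invariant partial order, and only finitely many flags lie below a given one. Moreover the following hold.
\begin{enumerate}
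\item If $y\leqslant x$, then $N(x)_e\leqslant N(y)_e$ and $(x_0)_e\leqslant(y_0)_e$, so there is a map $R(y)\to R(x)$. The group $x_0\cap y_0$ is full in $y_0$, and $x_0\cap y_0\adm x_0$. If also $z\leqslant y$, then $x_0\cap z_0\leqslant y_0$.
\item The ring $R(x)$ is a finite $R(x_0)$--module, and $x_0$ acts trivially on $L(x)$ by conjugation.
\item Let $H=y_0$. Then $N(y)_e=H_eC$ for a connected group $C$ which lies in $N(K,y)_e$ for every full subgroup $K$ of $H$.
\item For such $K$, the ring $R(K,y)$ is polynomial over $R(y)$, and
\[
R(K,y)\cong R(y)\otimes_{R(H)}R(K,H),\qquad \bQ\otimes_{R(H)}R(K,H)\cong H^*(BZ(K,H)_e).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Transitivity follows from the properties of $\adm$, and finiteness holds because a compact Lie group has finitely many open subgroups.

(1) A connected group which normalises a subgroup also normalises its open subgroups. This gives the first inclusion, and the second holds because $(y_0)_e=(x_{\alpha(0)})_e$. Next, $y_0\adm x_{\alpha(0)}$ and $x_0$ is full in $x_{\alpha(0)}$, so \eqref{eq:onecoset} applies. Finally $z_0\leqslant y_l$ and $x_0\cap y_l=x_0\cap y_0$.

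(2) The group $L(x)$ is a closed subgroup of $L(x_0)$, which gives finiteness. The finite normal subgroup $\pi_0(x_0)$ of $N(x)/(x_0)_e$ commutes with the identity component.

(3) Let $C$ be the identity component of the centraliser of $H$ in $N(y)$. As $H$ is normal in the compact group $N(y)$, it acts trivially on the quotient of Lie algebras. So it fixes an invariant complement to its own Lie algebra, and $N(y)_e=H_eC$.

(4) By (3), the maps $L(K,y)\to L(y)$ and $L(K,H)\to L(H)$ are onto. Both kernels have identity component $Z(K,H)_e$. Isogenies do not change the cohomology of connected groups' classifying spaces, and the Serre spectral sequences collapse since everything is even. So lifts to $R(K,H)$ of polynomial generators of $H^*(BZ(K,H)_e)$ freely generate both $R(K,H)$ over $R(H)$ and $R(K,y)$ over $R(y)$.
\end{proof}

\begin{definition}
The topological category $\tFl$ and the ordinary category $\Fl$ have the flags as objects, with
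\[
\tFl(y,x)=\{g\in G\mid gy\leqslant x\}/(y_0)_e,\qquad \Fl(y,x)=\{g\in G\mid gy\leqslant x\}/N(y)_e.
\]
Here $gy$ is the conjugate flag, and composition is multiplication. Let $q\colon\tFl\to\Fl$ be the quotient functor. Let $\Vx_d\subset\Fl$ be the full subcategory on the flags $H$ of length zero with $\dim H=d$.
\end{definition}

Composition is well defined by Lemma \ref{lem:flags}(1), and $R$ is a functor on $\Fl$. We have $\Fl(y,x)=\pi_0\tFl(y,x)$, and every component of $\tFl(y,x)$ is a free $L(y)$--orbit. Postcomposition is $L(y)$--equivariant, so it maps components homeomorphically to components. Hence every morphism is $q$--cartesian. In other words, $q$ is a right fibration of $\infty$--categories, with fibre $BL(x)$ over $x$.

\section{The algebraic model}\label{sec:model}

Let $R$ be one of the rings $R(x)$. A graded $R$--module $M$ is \textbf{pro-free} if it is flat and $\fm$--adically complete. Its \textbf{reduction} is $M/\fm M$. A dg module is called flat or pro-free if its underlying graded module is. We record some standard facts.

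\begin{lemma}\label{lem:profree}
\begin{enumerate}
\item The completion of a flat module is pro-free and has the same reduction. Products and summands of pro-free modules are pro-free, and surjections between them split.
\item Extension of scalars along a finite map $R\to R'$ of such rings preserves pro-free modules. So does restriction of scalars along a polynomial extension.
\item The tensor product of a flat dg module with a finitely generated module computes the derived tensor product. Pro-free dg modules are derived complete, and a map between them is a quasi-isomorphism if and only if its reduction is.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be flat with reduction $V$. A lift of $V$ gives a map $R\otimes V\to M$ which is bijective modulo every power of $\fm$. So the completion of $M$ is $\Hom_\bQ(R^\vee,V)$, where $\vee$ denotes the graded dual. For finitely generated $P$ we have $P\otimes_R\Hom_\bQ(R^\vee,V)=\Hom_\bQ(P^\vee,V)$, so this module is flat with reduction $V$. The pro-free modules are thus exactly the modules $\Hom_\bQ(R^\vee,V)$, and (1) and (2) follow. The first claim of (3) holds because finitely generated modules have finite free resolutions. A pro-free dg module is the homotopy limit of its quotients $M/\fm^iM$, so it is derived complete, and $\bQ\otimes_R^{\mathbb L}-$ detects equivalences of derived complete modules.
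\end{proof}

\begin{definition}
An object $M$ of $\cS_d$ is a dg module over the diagram $R$ on $\Vx_d$ such that each $M(H)$ is pro-free and $H$ acts trivially on $M(H)$. The objectwise completed tensor product makes $\cS_d$ symmetric monoidal.
\end{definition}

Explicitly, $M$ has semilinear conjugation maps $M(H)\to M(gHg^{-1})$, equal to the identity for $g\in H\cdot N_G(H)_e$. It also has semilinear \textbf{norm maps} $M(K)\to M(H)$ for $K\adm H$, which are transitive and commute with conjugation.

An $R$--module $A$ on all of $\Fl$ is \textbf{extended} if $R(x)\otimes_{R(x_0)}A(x_0)\to A(x)$ is an isomorphism for every $x$. Let $\cS$ be the category of extended dg modules such that $A(x)$ is pro-free and $x_0$ acts trivially on it. Restriction gives functors $r_d\colon\cS\to\cS_d$.

For $M\in\cS_d$ and a flag $x$ with $\dim x_0=d$, put $M(x)=R(x)\otimes_{R(x_0)}M(x_0)$. For any flag $y$ define
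\begin{equation}\label{eq:I}
(I_dM)(y)=\Big(\prod_KM(K,y)\Big)^{(y_0)_e}\cong\prod_{(K)}M(K,y)^{\pi_0Z(K,y_0)}.
\end{equation}
Here $K$ runs over the full subgroups of $y_0$ of dimension $d$, and $(K)$ over their $y_0$--conjugacy classes. Each $K$ acts trivially on its own factor and $y_0=K(y_0)_e$, so these are also the $y_0$--invariants. For $y\leqslant x$, the component at $K'$ of the map $(I_dM)(y)\to(I_dM)(x)$ is induced by $(K'\cap y_0,y)\leqslant(K',x)$.

By Lemmas \ref{lem:flags} and \ref{lem:profree}, this defines a lax symmetric monoidal functor $I_d\colon\cS_d\to\cS$ which preserves quasi-isomorphisms. We have $r_dI_d=\mathrm{id}$, and $r_aI_d=0$ for $a<d$. The maps $A(y)\to A(K,y)$ give a natural map $\eta\colon A\to I_dr_dA$, which exhibits $I_d$ as the right adjoint of $r_d$.

We now invert Euler classes. Let $a<d=\dim H$ and let $U$ be a complex representation of $G$. For $K$ full in $H$, the group $L(K,H)$ acts on $U^K/U^H$. Put
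\[
\chi_H(U)=\big(e(U^K/U^H)\big)_K\in(I_aR)(H),
\]
where $e$ is the Euler class. These elements form a multiplicative set $\cE_H$. Each is a finite sum of homogeneous elements supported on complementary idempotents of degree zero, so inverting them preserves gradings. For $M\in\cS_a$ define
\[
(T_{da}M)(H)=\big(\cE_H^{-1}(I_aM)(H)\big)^\wedge_\fm,
\]
where $\fm$ is the augmentation ideal of $R(H)$. Let $\lambda\colon(I_aM)(H)\to(T_{da}M)(H)$ be the canonical map.

\begin{lemma}\label{lem:T}
The norm maps of $r_dI_aM$ extend uniquely to $T_{da}M$. This gives an additive, lax symmetric monoidal functor $T_{da}\colon\cS_a\to\cS_d$ which preserves quasi-isomorphisms. For $a<b<d$ the composite
\[
r_dI_a\xrightarrow{\ \eta\ }r_dI_br_bI_a\xrightarrow{\ \lambda\lambda\ }T_{db}T_{ba}
\]
extends uniquely to a monoidal transformation $\Delta\colon T_{da}\to T_{db}T_{ba}$, and these transformations are coassociative.
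\end{lemma}
\begin{proof}
The values are pro-free, and quasi-isomorphisms are preserved, by Lemma \ref{lem:profree}. The maps to be extended are linear over the corresponding ring maps for $M=R$, and we ask the same of the extensions. So it suffices to show that these ring maps send Euler classes to units. Uniqueness then gives all the compatibilities.

Let $H\adm H'$. Choose a $G$--representation $U'$ whose restriction to $H'$ has $U_1=U\otimes\bC[H'/H]$ as a summand. Let $K'$ be full in $H'$ and put $K=K'\cap H$. By \eqref{eq:onecoset}, $U_1^{K'}/U_1^{H'}\cong U^K/U^H$ as representations of $Z(K',H')$. The reduction of $(I_aR)(H')$ is $\prod_{(K')}H^*(BZ(K',H'))$, and in this ring the image of $\chi_H(U)$ therefore divides $\chi_{H'}(U')$. So the image of $\chi_H(U)$ in $(T_{da}R)(H')$ is a unit modulo $\fm$, and hence a unit by completeness.

For $\Delta$, let $(J,K,H)$ be a flag with dimensions $a,b,d$. In $R(J,K,H)$ we have
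\[
e(U^J/U^H)=e(U^J/U^K)\,e(U^K/U^H).
\]
Thus $\chi_H(U)$ maps to the product of the family $(\chi_K(U))_K$ with a class that $T_{db}$ inverts. Each $\chi_K(U)$ is inverted by $T_{ba}$. The degrees of the inverses are bounded independently of $K$, so the family is a unit in the graded product.
\end{proof}

\begin{definition}\label{def:model}
An object $M$ of $\cA_\cO(G)$ consists of objects $M_d\in\cS_d$ for $0\leqslant d\leqslant n$ and maps $\beta\colon M_d\to T_{da}M_a$ in $\cS_d$ for $a<d$, such that the square
\[
\xymatrix@C=3.5pc{
M_d\ar[r]^-\beta\ar[d]_\beta & T_{db}M_b\ar[d]^{T_{db}\beta}\\
T_{da}M_a\ar[r]^-\Delta & T_{db}T_{ba}M_a
}
\]
commutes whenever $a<b<d$. Morphisms are families of maps which commute with $\beta$. We write $M(H)=M_{\dim H}(H)$, and call a morphism a quasi-isomorphism if it is one at every $H$. The tensor product is formed in each $\cS_d$.
\end{definition}

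A commutative algebra in $\cA_\cO(G)$ is thus an object in which every $M(H)$ is a cdga over $R(H)$ and all structure maps are maps of algebras.

For $A\in\cS$, the maps $\lambda\eta\colon r_dA\to T_{da}r_aA$ make $rA=(r_dA)_d$ an object of $\cA_\cO(G)$. This follows from the naturality of $\eta$ and the definition of $\Delta$.

\section{Diagrams of complete algebras}\label{sec:diagrams}

We now pass to $\infty$--categories, where tensor products and completeness are meant in the derived sense. Let $L$ be a compact connected Lie group. Then $Y\mapsto Y^{hL}$ is an equivalence from $\Fun(BL,D(\bQ))$ to the complete $C^*(BL)$--modules, and its inverse is the symmetric monoidal functor $\bQ\otimes_{C^*(BL)}-$; see \cite{PW, Heard}.

Since $q$ is a right fibration, right Kan extension along it is computed fibrewise: $(q_*Y)(x)=Y(x)^{hL(x)}$. Theorem \ref{thm:formal} provides an equivalence $q_*\bQ\simeq R$ in $\Fun(\Fl,\CAlg)$ which is the identity on homotopy groups. We fix one.

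\begin{lemma}\label{lem:koszul}
The functor $q_*$ is an equivalence from $\Fun(\tFl,\CAlg)$ to the objectwise complete $R$--algebras in $\Fun(\Fl,\CAlg)$. The same holds for modules, and over any subcategory of $\Fl$.
\end{lemma}
\begin{proof}
The left adjoint is $A\mapsto\bQ\otimes_{q^*R}q^*A$. At each $x$, the unit and counit are those of the equivalence just recalled for $L(x)$.
\end{proof}

We write $\bar A$ for the diagram on $\tFl$ corresponding to $A$, so that $\bar A(x)=\bQ\otimes_{R(x)}A(x)$. The space of augmentations of $R(x)$ is simply connected. So for a strict pro-free diagram, $\pi_*\bar A(x)$ is naturally the homology of the reduction of $A(x)$.

\begin{definition}
Let $\cP$ be the $\infty$--category of complete, extended $R$--algebras on $\Fl$. Let $\cP_d'$ be the $\infty$--category of complete $R$--algebras on $\Vx_d$. Let $\cP_d\subset\cP'_d$ consist of those $Y$ for which each $H$ acts trivially on $\pi_*Y(H)$.
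\end{definition}

A complete algebra $A$ is extended exactly when all the maps $\bar A(x_0)\to\bar A(x)$ are equivalences. The group $\pi_0H$ commutes with $L(H)$, so its averaging idempotents on $Y(H)$ and $\bar Y(H)$ correspond. Thus membership of $\cP_d$ can be tested on $\pi_*\bar Y(H)$.

\begin{lemma}\label{lem:I}
The restriction $r_d\colon\cP\to\cP'_d$ has a right adjoint $I_d$, given by the derived form of \eqref{eq:I}. Moreover
\[
\overline{I_dY}(H)\simeq\prod_{(K)}\bar Y(K)^{hZ(K,H)},
\]
where $K$ is full in $H$ of dimension $d$. The unit of the adjunction is induced by the maps $\bar A(H)\to\bar A(K,H)\simeq\bar A(K)$.
\end{lemma}
\begin{proof}
Let $\Fl_d\subset\Fl$ be the full subcategory of flags with $\dim x_0=d$. The functor $x\mapsto x_0$ is right adjoint to the inclusion $\Vx_d\subset\Fl_d$. So the restriction to $\Fl_d$ of an extended algebra $A$ is the free extension of $r_dA$ as an $R$--algebra. Maps $r_dA\to Y$ are therefore the same as maps from $A$ to the right Kan extension of $x\mapsto Y(x)=R(x)\otimes_{R(x_0)}Y(x_0)$ along $\Fl_d\subset\Fl$.

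The comma category $y\downarrow\Fl_d$ is equivalent to the category of flags $x\geqslant y$ in $\Fl_d$, with those morphisms that are represented by elements of $N(y)_e$. The flags $(K,y)$ form a full subgroupoid, and its inclusion has the right adjoint $x\mapsto(x_0\cap y_0,y)$. So the limit may be taken over this groupoid, whose automorphism groups are finite. By Lemma \ref{lem:flags}(3) the result is \eqref{eq:I}. It is complete and extended by parts (2) and (4) of that lemma.

Now take $y=H$. The automorphism group of $(K,H)$ in the groupoid is the component group of $L'=(N_G(H)_e\cap N_G(K))/K_e$, and $L'_e=L(K,H)$. So the factor at $K$ is $\bar Y(K)^{hL'}$. The group $L'$ has $Z(K,H)$ as a normal subgroup with quotient $L(H)$. Hence this factor is $(\bar Y(K)^{hZ(K,H)})^{hL(H)}$, and the last two claims follow.
\end{proof}

Let $\cB_d=\prod_{(H)}\Fun(BW_GH,D(\bQ))$, with one factor for each conjugacy class of dimension $d$. If $Y\in\cP_d$, then the action of $N_G(H)/H_e$ on $\bar Y(H)$ factors through $W_GH$. This gives a forgetful functor $\cP_d\to\cB_d$.

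\begin{lemma}\label{lem:Pd}
\begin{enumerate}
\item The functor $\cP_d\to\cB_d$ is conservative and preserves geometric realisations. It has a left adjoint $V\mapsto Y$, with
\[
\pi_*\bar Y(H)=\Sym\Big(\big(\textstyle\bigoplus_{K\adm H}\pi_*V(K)\big)_H\Big).
\]
\item Let $M$ be a commutative algebra in $\cS_d$. Every map $Y\to M$ in $\cP_d$ is equivalent, over $M$, to a map of commutative algebras in $\cS_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Vx'_d$ be the quotient of $\Vx_d$ in which $g\colon K\to H$ is identified with $hg$ for all $h\in H$. The diagram $R$ factors through it. Restriction of dg $R$--modules from $\Vx'_d$ to $\Vx_d$ is fully faithful and symmetric monoidal, and it has the exact left adjoint $M\mapsto(H\mapsto M(H)_H)$. So it remains fully faithful on derived $\infty$--categories, and its image consists of the modules for which each $H$ acts trivially on homology. Thus $\cP_d$ is the $\infty$--category of complete $R$--algebras on $\Vx'_d$.

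(1) The first two claims hold objectwise for the diagrams $\bar Y$. The left adjoint is left Kan extension from the subcategory of isomorphisms, followed by coinvariants and then the symmetric algebra. The comma category computing the Kan extension at $H$ is equivalent to the set $\{K\mid K\adm H\}$, which gives the formula.

(2) The $R$--algebras on $\Vx_d'$ are presented by the projective model structure on strict diagrams of cdgas under $R$, in which every object is fibrant. Represent the map by $Y'\to M$ with $Y'$ cofibrant. Each $Y'(H)$ is a retract of a free graded commutative $R(H)$--algebra, so it is flat. The map factors through the objectwise completion of $Y'$, which lies in $\cS_d$. The completion map is an isomorphism on reductions, and its source and target are derived complete. Hence it is a quasi-isomorphism.
\end{proof}

\section{Strategy for comparing the homotopy theories}\label{sec:strategy}

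Both sides of the main theorem are built by gluing together the categories $\cP_d$. This section isolates the properties which determine the result.

Suppose that $A=I_aY$ with $Y\in\cP_a$, and let $d>a$. Then $A$ is an algebra over $I_aR$. We call a map $r_dA\to Y'$ in $\cP'_d$ an \textbf{Euler localisation} if it induces isomorphisms
\[
\cE_H^{-1}\pi_*\bar A(H)\cong\pi_*\bar Y'(H)\qquad(\dim H=d).
\]
For a left exact functor $g\colon\cC\to\cP_d$, let $\Gl(g)$ be the $\infty$--category of triples $(X,Y,f)$ with $X\in\cC$, $Y\in\cP_d$ and $f\colon Y\to gX$. There are left exact embeddings
\[
j\colon\cC\to\Gl(g),\quad jX=(X,gX,\mathrm{id}),\qquad\qquad i\colon\cP_d\to\Gl(g),\quad iY=(*,Y,Y\to *).
\]

\begin{definition}\label{def:tower}
An \textbf{Euler tower} consists of $\infty$--categories $*=\cC_{-1},\cC_0,\dots,\cC_n$ with finite limits and left exact functors $\Xi_d\colon\cC_d\to\cP$, together with the following data for $0\leqslant d\leqslant n$.
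\begin{enumerate}
\item A left exact functor $g_d\colon\cC_{d-1}\to\cP_d$ and an equivalence $\cC_d\simeq\Gl(g_d)$.
\item A transformation $\lambda_d\colon r_d\Xi_{d-1}\to g_d$ and a natural equivalence
\[
\Xi_d(X,Y,f)\simeq\Xi_{d-1}X\times_{I_dg_dX}I_dY,
\]
where the pullback is formed along the adjoint of $\lambda_d$.
\end{enumerate}
An object is \textbf{pure} of dimension $a$ if it has the form $j\cdots jiY$ with $Y\in\cP_a$. By (2), its image in $\cP$ is $I_aY$. We impose one condition.
\begin{enumerate}
\item[(3)] The map $\lambda_d$ is an Euler localisation at every pure object of $\cC_{d-1}$.
\end{enumerate}
\end{definition}

The next lemma is a form of the usual fracture cube; compare \cite{AB}.

\begin{lemma}\label{lem:cube}
In an Euler tower, the identity functor of $\cC_d$ is the limit of a finite, weakly contractible diagram of endofunctors $\ell_\sigma$ with pure values, for every $d\geqslant0$.
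\end{lemma}
\begin{proof}
Every object of $\cC_0$ is pure. Suppose that the $\ell_\sigma$ are given on $\cC_{d-1}$. Since $j$ and $ig_d$ are left exact and the indexing category is weakly contractible, there are natural equivalences
\[
(X,Y,f)\ \simeq\ jX\times_{ig_dX}iY\ \simeq\ \lim_\sigma\big(j\ell_\sigma X\times_{ig_d\ell_\sigma X}iY\big).
\]
This is a limit of pure objects, indexed on the product of the previous category with a cospan.
\end{proof}

\begin{theorem}\label{thm:unique}
For any two Euler towers there are equivalences $\cC_d\simeq\cC'_d$ which are compatible with $\Xi_d$, $g_d$, $\lambda_d$ and the gluing descriptions.
\end{theorem}
\begin{proof}
For $d=0$ both categories are $\cP_0$ and both functors $\Xi_0$ are $I_0$. By induction, identify the two towers up to stage $d-1$. This identifies their pure objects. We then have two transformations
\[
g_d\longleftarrow r_d\Xi_{d-1}\lra g'_d.
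\]
Restrict them to the full subcategory of pure objects, and let $g''$ be their pushout in functors to $\cP'_d$. By Lemma \ref{lem:koszul}, $\overline{g''X}(H)$ is the relative tensor product of $\overline{g_dX}(H)$ and $\overline{g'_dX}(H)$ over $\overline{\Xi_{d-1}X}(H)$. On homotopy groups the two factors are the same localisation of the base. Localisations are flat and idempotent, so $g_d\to g''\leftarrow g'_d$ are equivalences.

We have obtained an equivalence $g_d\simeq g_d'$ under $r_d\Xi_{d-1}$ on pure objects. Precompose it with the diagram of Lemma \ref{lem:cube} and take the limit. All three functors are left exact, so this gives an equivalence $g_d\simeq g'_d$ under $r_d\Xi_{d-1}$ on the whole of $\cC_{d-1}$. Now (1) identifies $\cC_d$ with $\cC_d'$, and (2) identifies $\Xi_d$ with $\Xi'_d$.
\end{proof}

\section{The topological tower}\label{sec:top}

We show that the categories $\Alg_{\leqslant d}$ form an Euler tower, beginning with the additive calculations. Let $e_H$ be the idempotent of the rational Burnside ring of $H$ which is supported on the full subgroups. It is inflated from the finite group $\pi_0H$.

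\begin{lemma}\label{lem:additive}
Let $X\in\Sp^G_d$.
\begin{enumerate}
\item For every $H$, restriction gives an equivalence $e_HX^H\simeq\prod_{(K)}(\Phi^KX)^{hW_HK}$, where $K$ is full in $H$ of dimension $d$.
\item If $\dim H>d$, then $\pi_*(e_HX^H)\to\Phi^H_*X$ is the localisation at the classes $\chi_H(U)$, which act through $\prod_{(K)}H^*(BW_HK)$.
\item Geometric fixed points define an equivalence $\Sp^G_d\to\cB_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Restriction to $H$ takes $\Sp^G_d$ to $\Sp^H_d$. For $X\in\Sp^H_d$ and an $H$--space $B$, consider the natural map
\begin{equation}\label{eq:maps}
F(B_+,X)^H\lra\prod_{(K)}F(B^K_+,\Phi^KX)^{hW_HK},
\end{equation}
with a factor for every $H$--conjugacy class of subgroups of dimension $d$. Both sides turn homotopy colimits in $B$ into limits, and both invert $E\cF_d\times B\to B$. So to prove that \eqref{eq:maps} is an equivalence we may take $B=H/J$ with $\dim J\leqslant d$.

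If $\dim J<d$, both sides vanish. If $\dim J=d$, decomposing each $(H/J)^K$ into its finitely many $W_HK$--orbits turns the map into
\[
X^J\lra\prod_{(K)\text{ open in }J}(\Phi^KX)^{hW_JK}.
\]
As a $J$--spectrum, $X$ is trivial at all subgroups that do not contain $J_e$. So this map is the rational splitting \cite[Appendix A]{GM} of the $\pi_0J$--spectrum $X^{J_e}\simeq\Phi^{J_e}X$, and it is an equivalence. For (1), take $B$ to be a point and apply $e_H$.

For (2), we have $\Phi^HX=\colim_Ue_H(S^{U/U^H}\sm X)^H$, where $U$ runs over complex representations of $G$. Each $S^{U/U^H}\sm X$ lies in $\Sp^H_d$, so the term at $U$ is
\[
\prod_{(K)}\big(S^{U^K/U^H}\sm\Phi^KX\big)^{hW_HK}.
\]
Under the Thom isomorphisms, the map from the term at $U$ to the term at $U\oplus U'$ is multiplication by $\chi_H(U')$.

For (3), the functor preserves colimits. The spectra $L_d\Sigma^\infty B_+$ generate its source, so \eqref{eq:maps} with $H=G$ shows that it is fully faithful. If $\dim H=d$, it sends $L_d(G_+\sm_He_HS_\bQ)$ to the free module on $W_GH$ in the factor $(H)$, and to zero in the other factors. These objects generate $\cB_d$.
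\end{proof}

The next construction is the only place where coherent structure has to be produced by hand. For finite subgroups and $\cO=\Comm$, the underlying spectra and norms are those used by Wimmer \cite{Wim}.

\begin{proposition}\label{prop:Xi}
There is a left exact functor $\Xi\colon\Alg_{\leqslant n}\to\cP$ with $\overline{\Xi X}(x)\simeq e_{x_0}X^{x_0}$, compatibly with conjugation. For $K$ full in $H$, the relation $H\leqslant(K,H)$ induces restriction. The maps $\pi_*\overline{\Xi X}(H)\to\Phi^H_*X$ are multiplicative, and they carry the map induced by $K\adm H$ to the geometric norm.
\end{proposition}
\begin{proof}
Let $X$ be an $\cO$--algebra in orthogonal $G$--spectra, and replace it by $QX$.

\emph{Step 1: the spectra.} Let $\rho_H=\bR[\pi_0H]$, with $\pi_0H$ as orthonormal basis, and let $u_H$ be the unit vector in the direction of the sum of the basis. Define an orthogonal spectrum by
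\[
X\langle H\rangle(V)=\Map\big(\bR_{>0},\,X(V\otimes\rho_H)^H\big).
\]
Suspension by a vector $v$ acts at the parameter $t$ as suspension by $tv\otimes u_H$. The parameter will absorb a change of scale in the norms.

Evaluation at $t=1$ is a level equivalence. By \eqref{eq:Q}, $X\langle H\rangle$ is thus a model for $(S^{\infty(\rho_H-1)}\sm X)^H$, which is $e_HX^H$ when $X$ is rational. The projection from $X^H$ is induced by the inclusion of $u_H$. An element $g\in G$ gives a map $X\langle H\rangle\to X\langle gHg^{-1}\rangle$, by acting on $X$ and conjugating $\pi_0H$. This map is continuous in $g$, it is the identity for $g\in H_e$, and it is compatible with the projections from fixed points.

\emph{Step 2: restriction and translation.} Let $y\leqslant x$ and put
\[
K=y_0,\qquad H=x_0,\qquad J=H\cap K,\qquad S(y,x)=H/J.
\]
By Lemma \ref{lem:flags}(1), $S(y,x)$ is an admissible $H$--set and $\pi_0J\to\pi_0K$ is onto. Pulling back functions and rescaling gives a $J$--equivariant isometry $\iota\colon\rho_K\to\rho_J$ with $\iota u_K=u_J$. For a coset $s=hJ$ define
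\[
\varphi_s\colon X(V\otimes\rho_K)^K\lra X(V\otimes\bR[\pi_0s]),\qquad\xi\longmapsto h\cdot\iota_*\xi,
\]
where $h$ acts on $X$ and translates $\pi_0J$ to $\pi_0s$. This depends only on $s$, because $\iota_*\xi$ is fixed by $J$. Note that $\bigoplus_s\bR[\pi_0s]=\rho_H$.

If also $z\leqslant y$, then $J$ acts transitively on $S(z,y)$ by \eqref{eq:onecoset}, with stabiliser $H\cap z_0$. Hence
\begin{equation}\label{eq:S}
S(z,x)\cong H\times_JS(z,y).
\end{equation}
The map $\iota$ above restricts on $\rho_{K\cap z_0}$ to the corresponding map $\rho_{K\cap z_0}\to\rho_{H\cap z_0}$, since the two surjections of component groups have the same kernel. The isometries $\iota$ are also transitive. It follows that if $s'\in S(z,y)$, then $h\iota_*\circ\varphi_{s'}=\varphi_{[h,s']}$.

\emph{Step 3: a coloured operad.} Define a topological operad $\cN$ whose colours are the flags. An operation $(y^1,\dots,y^m)\to x$ consists of morphisms $g_i\colon y^i\to x$ in $\tFl$ and a point
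\[
\omega\in\cO(S_1\amalg\cdots\amalg S_m)^{x_0},\qquad S_i=S(g_iy^i,x).
\]
The sets $S_i$ are locally constant in the $g_i$. To compose with operations into the $y^i$, compose the morphisms in $\tFl$ and transport the given points of $\cO$ along the $g_i$, obtaining points $\omega_i$. Then substitute $h\omega_i$ into the input of $\omega$ labelled by the coset of $h$ in $S_i$. By \eqref{eq:S} the result is an $x_0$--fixed operation indexed on the correct set. The operad axioms follow from those of $\cO$.

The spectra $X\langle x_0\rangle$ form an $\cN$--algebra. An operation first applies the conjugations $g_i$. It then sends elements $f_i$ at levels $V_i$ to the function
\[
t\longmapsto\omega\Big(\big(\varphi_s\,f_i(t/\sqrt{|S_i|})\big)_{i,\ s\in S_i}\Big)\ \in\ X\big((V_1\oplus\cdots\oplus V_m)\otimes\rho_{x_0}\big)^{x_0}.
\]
Suppose that $f_i$ is suspended by $v$. Each factor $s\in S_i$ is then suspended by $tv\otimes u_s/\sqrt{|S_i|}$, where $u_s$ is the unit diagonal vector of $\bR[\pi_0s]$. These vectors add up to $tv\otimes u_{x_0}$. So the formula defines a map out of the smash product of the spectra. It respects composition by the last identity of Step 2, and because the numbers $|S(y,x)|$ are multiplicative by \eqref{eq:S}.

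\emph{Step 4: rectification.} The points $\omega$ range over contractible spaces. Forgetting them is therefore a weak equivalence from $\cN$ to the coloured operad whose algebras are $\tFl$--diagrams of commutative monoids. A weak equivalence of simplicial coloured operads induces a Quillen equivalence on algebras in symmetric spectra \cite[Theorem 1.4]{EM}. Passing to singular complexes, we obtain a diagram of $E_\infty$--rings on $\tFl$, functorially in $X$. By Step 1 this functor inverts stable equivalences.

For rational $X$ the diagram lies in $\Fun(\tFl,\CAlg)$, and it inverts the maps $x_0\to x$. We define $\Xi X\in\cP$ to be its image under $q_*$. Left exactness is checked on the spectra $e_HX^H$. The remaining claims are read off from the formula in Step 3.
\end{proof}

\begin{proposition}\label{prop:layer}
The functor $r_d\Xi\colon\Alg_d\to\cP_d$ is an equivalence.
\end{proposition}
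\begin{proof}
If $X\in\Alg_d$ and $\dim H=d$, then $e_HX^H\simeq\Phi^HX$. So the functor lands in $\cP_d$, and it covers the equivalence $\Sp^G_d\simeq\cB_d$ of Lemma \ref{lem:additive}. Both forgetful functors are conservative, preserve geometric realisations and have left adjoints, by Lemma \ref{lem:monadic}, Corollary \ref{cor:lift} and Lemma \ref{lem:Pd}.

By the comparison theorem for monadic functors \cite[Corollary 4.7.3.16]{HA}, it suffices to show that $r_d\Xi$ preserves free objects. The free object of $\Alg_d$ on $X$ is $L_d\bP X$. By Lemma \ref{lem:Pd}(1) and Proposition \ref{prop:Xi}, the comparison map induces at $H$ the map $\theta$ of Proposition \ref{prop:free}. This is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:top}
The categories $\Alg_{\leqslant d}$, with the restrictions of $\Xi$, form an Euler tower.
\end{theorem}
\begin{proof}
Put $g_d=r_d\Xi L_d$ and let $\lambda_d$ be induced by $\mathrm{id}\to L_d$. For $X\in\Alg_{\leqslant d}$ there is a natural square of algebras
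\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
X\ar[r]\ar[d] & L_dX\ar[d]\\
L_{\leqslant d-1}X\ar[r] & L_dL_{\leqslant d-1}X.
}}
\end{equation}
It is a pullback, as one checks on $\Phi^H$ for $\dim H\leqslant d$. Conversely, let $X'\in\Alg_{\leqslant d-1}$ and let $Y\to L_dX'$ be a map in $\Alg_d$. The same check shows that $X'\times_{L_dX'}Y$ has localisations $X'$ and $Y$. These two constructions are adjoint, so they are inverse equivalences. With Proposition \ref{prop:layer} this gives part (1) of Definition \ref{def:tower}. The pure objects of dimension $a$ are the objects of $\Alg_a$.

Let $Y\in\Alg_d$. Homotopy fixed points for $Z(K,H)$ and for $W_HK$ agree rationally. So Lemmas \ref{lem:I} and \ref{lem:additive}(1) show that the unit $\Xi Y\to I_dr_d\Xi Y$ is an equivalence. Applying $\Xi$ to \eqref{eq:square} now gives (2). Finally, the map induced by $\lambda_d$ at $H$ is $e_HX^H\to\Phi^HX$, so (3) is Lemma \ref{lem:additive}(2).
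\end{proof}

\section{The algebraic tower}\label{sec:alg}

Let $\cM_d$ be the ordinary category of commutative algebras as in Definition \ref{def:model}, but with components $M_0,\dots,M_d$ only. For $M\in\cM_{d-1}$ let $g_dM$ be the equaliser
\[
g_dM\lra\prod_{a<d}T_{da}M_a\rightrightarrows\prod_{a<b<d}T_{db}T_{ba}M_a
\]
of the maps given by $\Delta$ and by $T_{db}\beta$. To extend $M$ to an object of $\cM_d$ is to give a commutative algebra $M_d$ in $\cS_d$ and an algebra map $M_d\to g_dM$. When $M$ has further components, $g_dM$ refers to its truncation.

Call $M\to M'$ a \textbf{fibration} if every map
\begin{equation}\label{eq:matching}
M_a\lra M'_a\times_{g_aM'}g_aM
\end{equation}
is surjective. Call $M$ \textbf{fibrant} if $M\to0$ is a fibration.

For $V\in\cS_a$, the \textbf{cofree} object $C(V)$ has components $0$ below $a$, $V$ at $a$, and $T_{ba}V$ at $b>a$. Its structure maps are identities and the maps $\Delta$. By coassociativity, projection to the factor $a$ is an isomorphism $g_dC(V)\cong T_{da}V$ for $d>a$. All these constructions still make sense after forgetting products, differentials and norm maps, while keeping conjugations. We say that a statement holds \emph{additively} if it holds after doing so.

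\begin{lemma}\label{lem:split}
Let $M\to M'$ be a fibration and let $V_a$ be the kernel of \eqref{eq:matching}. Additively, the map is a projection $M'\oplus\bigoplus_aC(V_a)\to M'$.

On fibrant objects, $g_d$ takes values in the commutative algebras of $\cS_d$. It sends fibrations to surjections, and it preserves quasi-isomorphisms and pullbacks along fibrations.
\end{lemma}
\begin{proof}
Suppose that the splitting is constructed below $a$. The target of \eqref{eq:matching} is then additively $M'_a\oplus\bigoplus_{b<a}T_{ab}V_b$, which is pro-free. The surjection splits at each $H$ by Lemma \ref{lem:profree}. Averaging over $\pi_0N_G(H)$, for one $H$ in each conjugacy class, makes the splitting compatible with conjugation. This extends the decomposition to $a$.

The functor $g_d$ is additive, so all the other claims follow, except the one about quasi-isomorphisms. For that, let $M$ be fibrant. Its sub-objects $\bigoplus_{b\geqslant a}C(V_b)$ are natural and are preserved by the differential. Indeed, each is the kernel of the map from $M$ to the object obtained by truncating below $a$ and then repeatedly adjoining $g_b$ as the next component. So $g_dM$ has a natural finite filtration whose quotients are the dg modules $T_{da}V_a$ for $a<d$.

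Now take a quasi-isomorphism of fibrant objects. If it is a quasi-isomorphism on $V_b$ for all $b<a$, then it is one on $g_aM$ by Lemma \ref{lem:T}. It is then one on $V_a=\ker(M_a\to g_aM)$. Induction completes the proof.
\end{proof}

We use the following facts from \cite[Sections 7.5 and 7.6]{Cis}. The localisation of a category of fibrant objects has finite limits, and each of its morphisms is equivalent, over its target, to a fibration. Let $F$ be a functor from such a category to an $\infty$--category with finite limits. If $F$ inverts weak equivalences and preserves the terminal object and pullbacks along fibrations, then it induces a left exact functor on the localisation. The \emph{approximation theorem} says that this functor is an equivalence provided that $F$ reflects weak equivalences and that every map $Y\to FM$ is equivalent, over $FM$, to the image of a map $M'\to M$.

\begin{lemma}\label{lem:fibrant}
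The fibrant objects of $\cM_d$ form a category of fibrant objects. Its localisation $\cD_d$ at the quasi-isomorphisms is also the localisation of $\cM_d$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split}, pullbacks of fibrations exist and are fibrations with the same kernel. So trivial fibrations are also stable under pullback.

A commutative algebra $Y$ in $\cS_d$ has a functorial path object, the completion of $Y\otimes\bQ[t,dt]$. So maps of such algebras factor functorially as a quasi-isomorphism followed by a surjection. Now let $M\to M'$ be a map in $\cM_d$ with $M'$ fibrant. Having factored it below $a$ through $M''$, we factor $M_a\to M'_a\times_{g_aM'}g_aM''$ to define $M''_a$. This gives a functorial factorisation as a quasi-isomorphism followed by a fibration. The case $M'=0$ is a functorial fibrant replacement, which proves the second claim.
\end{proof}

\begin{theorem}\label{thm:alg}
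The categories $\cD_d$ form an Euler tower.
\end{theorem}
\begin{proof}
\emph{Step 1: gluing.} By Lemma \ref{lem:split}, $g_d$ induces a left exact functor $\cD_{d-1}\to\cP_d$. Sending $M$ to its truncation $M_{<d}$ and the map $M_d\to g_dM$ induces a left exact functor $\cD_d\to\Gl(g_d)$. We check the hypotheses of the approximation theorem. Weak equivalences are reflected, since they are detected by homology.

Let $(X,Y,f)$ map to the image of a fibrant $M$. We may assume that $X\to M_{<d}$ is a fibration $M'\to M_{<d}$ in $\cM_{d-1}$. The remaining data amount to a map
\[
Y\lra M_d\times_{g_dM}g_dM'
\]
in $\cP_d$. The strict pullback computes the homotopy pullback and lies in $\cS_d$. By Lemma \ref{lem:Pd}(2) we may take the map to be strict, and after factoring it we may take it to be surjective. This extends $M'$ to a fibrant object of $\cM_d$ over $M$, as required.

\emph{Step 2: the functors $\Xi_d$.} For fibrant $M\in\cM_d$ we construct, by induction and functorially, a commutative algebra $\Xi_dM$ in $\cS$ and a map $\epsilon$ from the truncation of $r\Xi_dM$ to $M$. Start with $\Xi_{-1}=0$. Given $A=\Xi_{d-1}M_{<d}$ and its map $\epsilon$, let $\lambda_d$ be the composite
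\[
r_dA\lra g_d(rA)\xrightarrow{\ g_d\epsilon\ }g_dM,
\]
and define
\[
\Xi_dM=A\times_{I_dg_dM}I_dM_d.
\]
Additively, $M_d\to g_dM$ is a split surjection. So this pullback lies in $\cS$ and is a homotopy pullback. It agrees with $A$ in dimensions below $d$, and the projection $r_d\Xi_dM\to M_d$ extends $\epsilon$.

By Lemma \ref{lem:I}, the strict functor $I_d$ and its unit represent the derived ones. So by induction $\Xi_d$ descends to a left exact functor $\cD_d\to\cP$ which satisfies part (2) of Definition \ref{def:tower}.

\emph{Step 3: pure objects.} By Lemma \ref{lem:Pd}(2), every pure object of dimension $a$ is equivalent to $C(Y)$ for a commutative algebra $Y$ in $\cS_a$. At this object, $\lambda_d$ is the canonical map $r_dI_aY\to T_{da}Y$. Completion does not change reductions, and localisation commutes with reduction and with homology. So $\lambda_d$ is an Euler localisation.
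\end{proof}

We can now put the two towers together.

\begin{theorem}\label{thm:main}
Let $G$ be a compact Lie group, and let $\cO$ be an $N_\infty$--operad or $\Comm$. There is an equivalence of $\infty$--categories
\[
\algin{\cO}{(G\textnormal{--}\Sp)_\bQ}\ \simeq\ \algin{\Comm}{\cA_\cO(G)},
\]
where the rational equivalences are inverted on the left and the quasi-isomorphisms on the right. If a rational algebra $X$ corresponds to $M$, then for every subgroup $H$
\[
M(H)\simeq(\Phi^HX)^{hL(H)}\qquad\text{and}\qquad H_*\big(M(H)/\fm M(H)\big)\cong\Phi^H_*X.
\]
The second isomorphism respects products, conjugations and norms.
\end{theorem}
\begin{proof}
The left hand side is $\Alg_{\leqslant n}$ by Corollary \ref{cor:lift}, and the right hand side is $\cD_n$ by Lemma \ref{lem:fibrant}. They are the top stages of Euler towers by Theorems \ref{thm:top} and \ref{thm:alg}, so they are equivalent by Theorem \ref{thm:unique}. The equivalence respects the projections to each $\cP_d$, so $M_d\simeq r_d\Xi L_dX$. The remaining statements follow from Proposition \ref{prop:Xi}.
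\end{proof}

\section{Norms in examples}\label{sec:examples}

\begin{example}
If $G$ is finite, then all flags have length zero and $R=\bQ$. The model consists of the diagrams of cdgas on the subcategory of the orbit category determined by $\adm$. This is the description found in \cite{BGK1} when there are no norms, in \cite{Wim} when all norms are present, and in \cite{Tig, BDL} in the intermediate cases.
\end{example}

\begin{example}\label{ex:circle}
Let $G=\bT$ be the circle and let $\cO=\Comm$. Then $R(\bT)=\bQ$ and $R(C_m)=R(C_m,\bT)=\bQ[c]$, with $c$ in degree $-2$. A strictly commutative rational ring $\bT$--spectrum is thus described by the following data:
\begin{itemize}
\item pro-free cdgas $M(C_m)$ over $\bQ[c]$, for $m\geqslant1$;
\item transitive $\bQ[c]$--algebra maps $M(C_l)\to M(C_m)$, for $l$ dividing $m$;
\item a cdga $M(\bT)$ and an algebra map $\beta\colon M(\bT)\to\cE_\bT^{-1}\prod_mM(C_m)$.
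\end{itemize}
The target of $\beta$ consists of the families in $\prod_mM(C_m)[c^{-1}]$ for which almost all entries lie in $M(C_m)$. There is no condition relating $\beta$ to the norms.
\end{example}

\begin{example}
For $G=O(2)$ and $\cO=\Comm$ there is such a condition. The finite full subgroups of $O(2)$ are the dihedral groups $D_{2m}$, whose Weyl groups $W$ have order two. The classes in $\cE_{O(2)}$ are idempotents with cofinite support, and inverting them passes to germs as $m\to\infty$. The requirement that $\beta$ commutes with norms says that the square
\[
\xymatrix{
M(SO(2))\ar[r]^-\beta\ar[d] & \cE_{SO(2)}^{-1}\prod_mM(C_m)\ar[d]\\
M(O(2))\ar[r]^-\beta & \colim_k\prod_{m\geqslant k}M(D_{2m})^W
}
\]
commutes. Its right hand map is induced by the norms from $C_m$ to $D_{2m}$.
\end{example}

One motivation for \cite{BGK1} was to make Greenlees' elliptic cohomology \cite{Gre05} commutative, and \cite{BGK2} does this without norms. The model produces a theory with the same defining property and with all norms. Let $C$ be an elliptic curve over a field of characteristic zero, and let $C\langle m\rangle$ be the divisor of points of exact order $m$.

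\begin{corollary}
There is a strictly commutative rational ring $\bT$--spectrum $EC$ such that
\[
\pi^\bT_{2i}(S^V\sm EC)\cong H^0\big(C;\mathcal O_C(D_V)\big),\qquad\pi^\bT_{2i-1}(S^V\sm EC)\cong H^1\big(C;\mathcal O_C(D_V)\big)
\]
for every complex representation $V$ with $V^\bT=0$, where $D_V=\sum_m\dim_\bC(V^{C_m})\,C\langle m\rangle$. Its norm from $C_l$ to $C_m$ is induced by multiplication by $m/l$ on $C$.
\end{corollary}
\begin{proof}
We give the data of Example \ref{ex:circle}, with zero differentials. Fix a non-zero invariant differential on $C$. Let $\widehat{\mathcal O}_m$ be the ring of functions on the formal neighbourhood of $C\langle m\rangle$, and let $\ell\in\widehat{\mathcal O}_m$ be the primitive of the differential which vanishes on $C\langle m\rangle$. It is a uniformiser. Put $M(C_m)=\widehat{\mathcal O}_m[u^{\pm1}]$, with $u$ in degree $2$ and $c=\ell u^{-1}$. This is pro-free over $\bQ[c]$.

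If $m=kl$, define the norm to be pullback along multiplication by $k$ on functions, with $u\mapsto ku$. Pullback multiplies $\ell$ by $k$, so $c$ is fixed. These maps are transitive. Let $M(\bT)=\mathcal K[u^{\pm1}]$, where $\mathcal K$ is the ring of rational functions with poles only at torsion points, and let $\beta$ be Laurent expansion. Let $EC$ be the corresponding ring spectrum.

Smash the square \eqref{eq:square} for $d=1$ with $S^V$ and take $\bT$--fixed points. On homotopy groups the right hand map is $\beta$. By the proof of Lemma \ref{lem:additive}(2), the bottom map is the inclusion of $\chi_\bT(V)^{-1}\prod_mM(C_m)$. So the homotopy groups of the pullback are the kernel and the desuspended cokernel of
\[
\mathcal K[u^{\pm1}]\lra\bigoplus_m\Big(\widehat{\mathcal O}_m[\ell^{-1}]\big/\ell^{-\dim V^{C_m}}\widehat{\mathcal O}_m\Big)[u^{\pm1}].
\]
In each even degree this is the complex of sections of an acyclic resolution of $\mathcal O_C(D_V)$.
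\end{proof}

\appendix
\section{Formality of the diagram of flags}

In this appendix we grade cohomologically. A diagram of cdgas is \textbf{formal} if it is joined to its cohomology by a zig-zag of objectwise quasi-isomorphisms. The zig-zag can then be chosen to induce the identity on cohomology. Chern--Weil theory gives formality over $\bR$, so we begin with descent to $\bQ$. The argument is an infinitesimal form of Sullivan's use of grading automorphisms \cite[Section 12]{Sul}.

\begin{lemma}\label{lem:descent}
Let $A$ be a diagram of rational cdgas on a small category. If $A\otimes\bR$ is formal, then so is $A$.
\end{lemma}
\begin{proof}
We may assume that $A$ is cofibrant in the projective model structure. Write $A_\bR=A\otimes\bR$, and let $\varepsilon$ have degree zero and square zero. The projection $H^*(A_\bR)[\varepsilon]\to H^*(A_\bR)$ has the multiplicative section $h\mapsto h+|h|h\varepsilon$. By formality, this is realised by a section of $A_\bR[\varepsilon]\to A_\bR$ in the homotopy category of diagrams. This projection is a fibration and $A$ is cofibrant, so the restriction of the section to $A$ is represented by a strict lift of the inclusion $A\to A_\bR$.

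Such a lift is a natural derivation $A\to A_\bR$ which commutes with the differential. Choose a $\bQ$--linear retraction $\bR\to\bQ$. The induced map $A_\bR\to A$ is $A$--linear. Composing with it gives a natural derivation $\delta$ of $A$, which commutes with the differential and acts on $H^m(A)$ as multiplication by $m$.

Consider $B=\bQ[t,dt,z^{\pm1}]\otimes A$, with $t$ and $z$ in degree zero and with differential
\[
d_A+dt\,(\partial_t+z\partial_z-\delta).
\]
This is a diagram of cdgas. It has an extra grading $B=\bigoplus_kB_k$ by powers of $z$. The operator $\partial_t+k-m$ on $H^m(A)[t]$ is bijective for $k\neq m$. For $k=m$ it is surjective with kernel $H^m(A)$. So the cohomology of $B_k$ is $H^k(A)$, concentrated in degree $k$, and the map $B\to A$ which sets $t=dt=0$ and $z=1$ is a quasi-isomorphism. The truncations $\tau_{\leqslant k}B_k$ together form a subalgebra of $B$, and we obtain quasi-isomorphisms of diagrams
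\[
A\longleftarrow\bigoplus_k\tau_{\leqslant k}B_k\lra H^*(A).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:formal}
There is an equivalence $q_*\bQ\simeq R$ in $\Fun(\Fl,\CAlg)$ which induces the identity on cohomology.
\end{theorem}
\begin{proof}
We first make the classifying spaces strictly functorial. For one subgroup $P$ in each conjugacy class of connected subgroups, choose a contractible free $W_GP$--space $E(P)$ which is an increasing union of Stiefel manifolds. For a conjugate $P'$ put
\[
E(P')=\{g\mid gPg^{-1}=P'\}\times_{N_G(P)}E(P).
\]
For a flag $x$ put $E_x=\prod_iE((x_i)_e)$. The group $G$ acts on this family of spaces. The subgroup $(x_0)_e$ acts trivially on $E_x$, and $L(x)$ acts freely because of the first factor. If $y\leqslant x$, then $(y_j)_e=(x_{\alpha(j)})_e$, so there is a projection $E_x\to E_y$.

Thus $E$ is a continuous contravariant functor on $\tFl$ with contractible values, and $B_x=E_x/L(x)$ is a contravariant functor on $\Fl$. The right fibration $q$ is classified by the left Kan extension of the terminal presheaf $E$, whose value at $x$ is $(E_x)_{hL(x)}$. The natural map $E\to q^*B$ identifies this with $B$. Hence $q_*\bQ$ is represented by the strict diagram $A(x)=A_{PL}(B_x)$ of polynomial forms.

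Each $B_x$ has cohomology of finite type. So $A\otimes\bR$ is naturally quasi-isomorphic to the diagram of de Rham algebras $\Omega(B_x)$; see \cite[Section 11]{FHT}. Here a form is a compatible family of forms on the finite stages. Let $W(\mathfrak l_x)$ be the Weil algebra of $L(x)$. There are maps
\[
\Omega(B_x)\lra\big(W(\mathfrak l_x)\otimes\Omega(E_x)\big)_{\mathrm{basic}}\longleftarrow W(\mathfrak l_x)_{\mathrm{basic}}=\Sym(\mathfrak l_x^*)^{L(x)}.
\]
By Cartan's theorem \cite{GuS}, the first is a quasi-isomorphism because the action is free, and the second because $E_x$ is contractible. Both are natural for homomorphisms of groups together with equivariant maps. The group $N(x)_e$ acts trivially on basic elements, so these are maps of diagrams on $\Fl$. The last diagram has zero differential. Hence $A\otimes\bR$ is formal, and Lemma \ref{lem:descent} completes the proof.
\end{proof}

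\end{document}
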